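\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\Id}{{\rm d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\area}{\mathrm{ar}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\qed}{\hfill$\blacksquare$\vspace{2mm}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title{The thermodynamic limit of Coulomb matter on nonparabolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a complete Riemannian $3$-manifold $M$ with a lower Ricci bound and a Gaussian upper heat kernel bound. Let $F(\Omega)$ be the grand canonical free energy of quantum electrons and nuclei which are confined to $\Omega\subset M$ and interact through the minimal positive Green's function. At every temperature, including zero, we construct a bounded function $f$ on $M$ such that
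\[
\Big|F(\Omega)-\int_\Omega f\Big|\leq C\,\vol\{x:\Id(x,\partial\Omega)<1\}
\]
for all bounded open $\Omega$. It follows, firstly, that the thermodynamic limit exists on every nonparabolic amenable cover of a closed $3$-manifold, with a remainder of surface order. Spin and periodic magnetic fields are allowed. In $\IR^3$ this adds a surface order remainder to the Lieb--Lebowitz theorem, for containers of arbitrary shape. Secondly, if $M$ has nonnegative Ricci curvature and Euclidean volume growth, then the thermodynamic limit exists and equals the Euclidean one.
\end{abstract}

\section{Introduction}

The mathematical theory of bulk matter in $\IR^3$ rests on two theorems, both of which are presented in \cite{LS}. Let $H(\Omega)$ be the Fock space Hamiltonian of electrons and nuclei in a bounded open set $\Omega$, with the chemical potentials included, and let
\[
F(\Omega)=-\beta^{-1}\log\tr\,\mathrm{e}^{-\beta H(\Omega)}
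\]
be the free energy. The first theorem, due to Dyson--Lenard and Lieb--Thirring, is the stability of matter,
\begin{align}
F(\Omega)\geq -C\,\vol(\Omega).\label{i1}
\end{align}
The second, due to Lieb and Lebowitz \cite{LL}, states that
\begin{align}
\lim_{n\to\infty}F(\Omega_n)/\vol(\Omega_n)\label{i2}
\end{align}
exists for sufficiently regular growing containers and does not depend on their shape. Stability excludes a collapse at short distances. For (\ref{i2}) one has to show in addition that the nonintegrable tail of the Coulomb potential is screened.

On a nonparabolic Riemannian $3$-manifold the Coulomb potential is replaced by the minimal positive Green's function. G\"uneysu \cite{Gu} asked which geometric features of $\IR^3$ are responsible for the stability of Coulomb systems. He showed that a Gaussian heat kernel bound suffices for one-electron atoms with spin and magnetic fields, and he raised the many-body problem. Stability of matter with fixed nuclei has been proved by Enciso \cite{En} for nonnegative Ricci curvature and Euclidean volume growth, and by Stuart \cite{St} for asymptotically Euclidean manifolds.

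These results are lower bounds. We know of no counterpart of (\ref{i2}) on a curved space, and the Euclidean proofs do not suggest one. Lieb and Lebowitz apply Newton's theorem to rotation invariant states. Later works allow crystals, periodic magnetic fields and disorder \cite{Fe,HLS,BL}, but they still use the Euclidean symmetry of the interaction, in \cite{HLS,BL} through the Graf--Schenker average over rigid motions \cite{GS}.

Our aim is to prove that the free energy is extensive without using any symmetry, with an error proportional to the surface of the container. To our knowledge such an error bound for electrons and nuclei has not been published even in $\IR^3$. For the classical one-component plasma in cubes it was obtained by Armstrong and Serfaty \cite{AS}. The proof is based on three observations:\vspace{2mm}

(i) {\it A Gibbs state cannot be improved by removing or inserting a particle. Together with a maximum principle, this bounds the mean square of the electrostatic potential.}\vspace{1.2mm}

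(ii) {\it Because of (i), a grounded conductor changes the free energy at most by a surface term. A closed conducting wall decouples its two sides exactly, in any geometry.}\vspace{1.2mm}

(iii) {\it The free energy of a large container can be distributed over unit cells in such a way that every subregion, once it is surrounded by a conductor, has the free energy of its cells up to a surface term.}\vspace{2mm}

Several ingredients are borrowed. In (i) we use the energy-entropy inequalities of Roepstorff, Araki and Sewell (see \cite{BR}). Related arguments, in which particles are moved, give local bounds for the classical Coulomb gas \cite{Th}. The smearing of charges goes back to Onsager, and level sets of the Green's function are used for this purpose in \cite{En,St}. The control of nearest neighbour distances is in the spirit of \cite{LY,LSZ}. The use of strong subadditivity in (iii) follows \cite{RR,HLS}.

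Section \ref{res} contains the setting, the main result (theorem \ref{main}), and its applications to periodic geometries (corollary \ref{per}) and to nonnegative Ricci curvature (theorem \ref{flat}). The two theorems are proved in sections \ref{bew} and \ref{bew2}.

Our nuclei are quantum particles, as in \cite{LL}, and our magnetic fields are external. Fixed nuclei and self-generated fields are not treated here, and we do not know whether the lower Ricci bound can be dropped.

\section{Main results}\label{res}

Throughout, $M$ is a connected noncompact Riemannian $3$-manifold without boundary, with distance $\Id(x,y)$, open balls $\K_r(x)$ and heat kernel $p_t(x,y)$. We set $L=-\Delta$. Integrals without a measure refer to the Riemannian volume. For $A\subset M$ and bounded open $\Omega\subset M$ let
\[
A^r:=\{x:\Id(x,A)<r\},\qquad \area(\Omega):=\vol\big((\partial\Omega)^1\big).
\]
Nonempty bounded open sets $\Omega_n$ form a {\it van Hove sequence} if $\area(\Omega_n)/\vol(\Omega_n)\to0$. Our geometric hypothesis is that of \cite{Gu}, together with a lower Ricci bound.\vspace{2mm}

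{\bf Assumption (G):} {\it $M$ is complete, and there are $C_1,C_2,C_3>0$ with}
\[
p_t(x,y)\leq C_1t^{-3/2}\mathrm{e}^{-\Id(x,y)^2/(C_2t)}\quad(t>0,\ x,y\in M),\qquad \mathrm{Ric}\geq-C_3 .
\]

Under (G), the Green's function $G=\int_0^\infty p_t\,\Id t$ exists and one has (see \cite{Gu})
\begin{align}
G(x,y)\leq \frac{C_0}{\Id(x,y)},\qquad \vol(\K_r(x))\geq cr^3,\qquad \|v\|_6\leq C\|\nabla v\|_2\quad(v\in\DD).\label{basic}
\end{align}
Here $\DD$ is the completion of the real space $\mathrm{C}_0^\infty(M)$ in the norm $\|\nabla v\|_2$.

\begin{Definition}
A species $s$ consists of a mass $m_s>0$, a charge $e_s\neq0$, a choice of Bose or Fermi statistics, and a Hermitian vector bundle $E_s\to M$ with a Hermitian covariant derivative $\nabla_s$ and a bounded self-adjoint endomorphism field $V_s$. Its one-particle operator is
\[
\mathscr{P}_s=(2m_s)^{-1}\nabla_s^\dagger\nabla_s+V_s .
\]
\end{Definition}

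The chemical potential is part of $V_s$. We fix finitely many species, subject to:\vspace{2mm}

{\bf Assumption (S):} {\it Charges of both signs occur, and all negative species are fermions. For all $s$, $x\in M$ and $r\leq1$, the lowest Dirichlet eigenvalue of $\nabla_s^\dagger\nabla_s$ on $\K_r(x)$ is at most $C_4r^{-2}$.}

\begin{Remark}\label{ex}{\rm
1. By the Li--Yau estimate, (G) holds if $M$ is complete with $\mathrm{Ric}\geq0$ and Euclidean volume growth. Under (G), the eigenvalue condition in (S) holds for trivial connections.

2. We call the data {\it periodic} if $M$ is a normal Riemannian cover of a closed manifold and every deck transformation preserves each $(E_s,\nabla_s,V_s)$ up to isomorphism. The eigenvalue condition then follows from compactness. By the Lichnerowicz formula, Pauli operators with periodic magnetic fields are included.

3. A nonparabolic normal cover of a closed $3$-manifold satisfies (G). Indeed, its deck group has at least cubic growth, which gives $p_t(x,x)\leq Ct^{-3/2}$ \cite{VSC} and then the Gaussian bound \cite{Gr}.}
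\end{Remark}

For bounded open $\Omega$, take the tensor product over $s$ of the Bose or Fermi Fock spaces over $\mathrm{L}^2(\Omega,E_s)$. On each {\it sector}, that is, for fixed particle numbers, let
\[
H(\Omega)=\sum_i\mathscr{P}_i+\frac12\sum_{i\neq j}e_ie_jG(x_i,x_j)
\]
with Dirichlet boundary conditions. The index $i$ runs over the particles of all species. By (\ref{basic}) and Kato's inequality the interaction is infinitesimally form bounded on each sector, so $H(\Omega)$ is self-adjoint as a direct sum. We put
\[
F(\Omega):=-\beta^{-1}\log\tr\,\mathrm{e}^{-\beta H(\Omega)}\quad(0<\beta<\infty),
\]
and $F(\Omega):=\min\sigma(H(\Omega))$ for $\beta=\infty$. These numbers are finite by (\ref{stab}) below. Our main result is:

\begin{Theorem}\label{main}
Assume (G) and (S), and let $\beta_0>0$. There is a constant $C$ such that for every $\beta\in[\beta_0,\infty]$ there is a measurable $f:M\to[-C,C]$ with
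\begin{align}
\Big|F(\Omega)-\int_\Omega f\Big|\leq C\,\area(\Omega)\quad\text{for all bounded open }\Omega\subset M.\label{haupt}
\end{align}
The constant depends only on $C_1,\dots,C_4$, $\beta_0$ and the numbers $m_s$, $e_s$, $\mathrm{rank}\,E_s$, $\|V_s\|_\infty$.
\end{Theorem}

No regularity of $\Omega$ is required, and there is no smallness condition on the density or the charges.

\begin{Corollary}\label{per}
Let $M$ be nonparabolic, let the data be periodic with an amenable deck group, and assume (S). For every $\beta\in(0,\infty]$ there are $f_0\in\IR$ and $C>0$ with
\begin{align}
|F(\Omega)-f_0\,\vol(\Omega)|\leq C\,\area(\Omega)\quad\text{for all bounded open }\Omega\subset M.\label{perest}
\end{align}
In particular, $F(\Omega_n)/\vol(\Omega_n)\to f_0$ along every van Hove sequence.
\end{Corollary}

{\it Proof.} The functions $f$ with $|f|\leq C$ and (\ref{haupt}) form a nonempty, convex, weak-$*$ compact subset of $\mathrm{L}^\infty(M)$, which is invariant under the deck group. By amenability it contains a fixed point $f$. Let $f_0$ be the mean of $f$ over a bounded fundamental domain. Only those translates of this domain which come within a fixed distance of $\partial\Omega$ contribute to $\int_\Omega(f-f_0)$, and their total volume is at most $C\area(\Omega)$. \qed

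\begin{Remark}{\rm
1. Van Hove sequences exist here by F\o lner's criterion, and $-f_0$ is the pressure. Examples are $\IR^3$ with any smooth periodic metric, the geometries Nil and Sol, and $\mathbb{Z}^k$-covers of closed hyperbolic $3$-manifolds with $k\geq3$. On hyperbolic space itself there are no van Hove sequences, and (\ref{haupt}) says no more than stability.

2. For a Euclidean cube of side $l$ we obtain $F=f_0l^3+O(l^2)$. The order of the remainder in (\ref{perest}) cannot be improved if $f_0\neq0$. To see this, add to the cube a disjoint $l\times l\times1$ slab which is cut into very small cubes. The volume grows by $l^2$, while by (\ref{stab}) the change of $F$ is arbitrarily small.}
\end{Remark}

For the manifolds of \cite{En,St} the limit can be identified.

\begin{Definition}
A van Hove sequence $(\Omega_n)$ is asymptotically flat if for all $r,\varepsilon>0$ the following volume fraction tends to $1$: that of the $x\in\Omega_n$ for which $\K_r(x)$ is $\varepsilon$-close to the Euclidean $r$-ball in the pointed Gromov--Hausdorff distance.
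\end{Definition}

\begin{Theorem}\label{flat}
Assume (G) and (S), with $\mathscr{P}_s=-(2m_s)^{-1}\Delta-\mu_s$ on trivial bundles and $\mu_s\in\IR$. Let $\beta\in(0,\infty]$, and let $f_{\IR^3}$ be the constant of corollary \ref{per} for the same species in Euclidean space.\vspace{1.2mm}

{\rm a)} Along every asymptotically flat van Hove sequence, $F(\Omega_n)/\vol(\Omega_n)\to f_{\IR^3}$.\vspace{1.2mm}

{\rm b)} If $\mathrm{Ric}\geq0$, or if $M$ is asymptotically Euclidean, then every van Hove sequence is asymptotically flat.
\end{Theorem}

Here ``asymptotically Euclidean'' only means that, outside a compact set, $M$ is the exterior of a ball in $\IR^3$ with $g_{ij}\to\delta_{ij}$ at infinity. For $\mathrm{Ric}\geq0$ the balls $\K_n(x)$ form a van Hove sequence. Matter on such a manifold therefore has the Euclidean equation of state, whatever the asymptotic cone of $M$ may be.

\section{Proof of theorem \ref{main}}\label{bew}

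Let $\beta_0\leq\beta<\infty$ until the last step. The letters $c,C$ denote positive constants with the dependence stated in the theorem. For a measure $\sigma$ we write $\sigma(v)=\int v\,\Id\sigma$, and $G(\sigma,\sigma')$ is the mutual energy of two measures.

We use the following standard consequences of (G), at radii $r\leq100$ \cite{Li,SC}. One has $\vol(\K_r(x))\leq Cr^3$, the Neumann--Poincar\'e inequality on balls, the mean value inequality for subharmonic functions, and Harnack's inequality for $L$ plus a bounded potential. The Dirichlet Green's function of $\K_6(x)$ with pole $x$ is at least $c/\Id(x,\bullet)$ on $\K_3(x)$, and $(L+1)^{-1}1_{\K_1(x)}\geq c_0>0$ on $\K_1(x)$. The Cheng--Yau estimate, applied to $G$ and to harmonic functions, gives
\begin{align}
\sup_{\K_1(x)}|\nabla v|\leq C\sup_{\K_2(x)}(|v|+|Lv|).\label{grad}
\end{align}
Moreover, $\vol(A^r)\leq C_r\vol(A^1)$ for all $A\subset M$ and all $r$.

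The heat kernel of $\nabla_s^\dagger\nabla_s$ is dominated by $p_t$ \cite{Gu2}. Hence the Dirichlet eigenvalues $\tau_n$ of this operator on a bounded open set $\Lambda$ satisfy
\begin{align}
\sum_n\mathrm{e}^{-t\tau_n}\leq Ct^{-3/2}\vol(\Lambda).\label{weyl}
\end{align}
By \cite{Ru}, the same kernel bound gives the Lieb--Thirring inequality $\tr(\nabla_s^\dagger\nabla_s\gamma)\geq c\int\rho_\gamma^{5/3}$ for operators $0\leq\gamma\leq1$ with density $\rho_\gamma$.

Finally, we fix a maximal $1$-separated set $\NN\subset M$ and Lipschitz functions $\theta_a\geq0$, $a\in\NN$, which vanish outside $\K_2(a)$ and satisfy $\sum_a\theta_a^2=1$ and $|\nabla\theta_a|\leq C$.\vspace{2mm}

Let $\Lambda\subset M$ be bounded and open. A {\it conductor} for $\Lambda$ is a compact, possibly empty, set $\Sigma$ with $\Id(\Sigma,\Lambda)\geq10$. For $0\leq t<\infty$ let $G_t$ be the minimal Green's function of $L+t1_\Sigma$, and put
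\[
R_t(x,y):=G(x,y)-G_t(x,y)=t\int_\Sigma G(x,\bullet)G_t(\bullet,y).
\]
Since $t\int_\Sigma G_t(\bullet,y)\leq1$, we have $0\leq R_t\leq C$ on $\Lambda^1\times\Lambda^1$. Also $G_t(x,y)\geq c/\Id(x,y)$ if $x\in\Lambda^1$ and $\Id(x,y)<3$. Define
\begin{align*}
H_t&:=H(\Lambda)-\frac12\sum_{i,j}e_ie_jR_t(x_i,x_j)\\
&\phantom{:}=\sum_i\Big(\mathscr{P}_i-\frac{e_i^2}2R_t(x_i,x_i)\Big)+\frac12\sum_{i\neq j}e_ie_jG_t(x_i,x_j).
\end{align*}
All estimates below are uniform in $\Lambda$, $\Sigma$ and $t$.

For a configuration $X=(x_i)$ of distinct points of $\Lambda$ let
\[
\phi:=\sum_ie_iG_t(x_i,\bullet),\qquad d_i:=\min\big(1,\min_{j\neq i}\Id(x_i,x_j)\big).
\]
For a function $\chi\geq0$ let
\[
N_\chi=\sum_i\chi(x_i),\qquad J_\chi=\sum_i\frac{\chi(x_i)}{d_i},\qquad U_\chi=\sum_{i\neq j}\chi(x_i)e_ie_jG_t(x_i,x_j),
\]
and let $T_\chi$ be the quadratic form $\Psi\mapsto\sum_i\int\chi(x_i)|\nabla_i\Psi|^2$. We write $N(A)$, $J(A)$, $T(A)$ if $\chi=1_A$, and $N,J,T$ if $\chi=1$. The balls $\K_{d_i/2}(x_i)$ are disjoint. So if $A$ lies in a ball of radius $2$, then $\sum_{x_i\in A}d_i^3\leq C$, and H\"older's inequality gives
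\begin{align}
N(A)^{4/3}\leq CJ(A).\label{NJ}
\end{align}

We now smear the charges. Let $\delta\in(0,1)$ be a small constant, to be fixed in the proof of lemma \ref{elec}. For a negative particle put $r_i=d_i/4$. For a positive particle put $r_i=\min(d_i^-/4,\,d_i/\delta)$, where $d_i^-$ is the minimum of $1$ and the distance to the nearest negative particle. Then $d_i/4\leq r_i\leq d_i/\delta$ and $r_i\leq1/4$. Two of the balls $B_i:=\K_{r_i}(x_i)$ can meet only if both particles are positive. Set
\[
\lambda_i:=2C_0/r_i,\qquad b_i:=(G_t(x_i,\bullet)-\lambda_i)_+ .
\]
The function $b_i$ has compact support in $B_i$, and $Lb_i=\delta_{x_i}-\nu_i$. Here $\nu_i$ is a probability measure on the level set $\{G_t(x_i,\bullet)=\lambda_i\}$, with potential $G_t\nu_i=\min(G_t(x_i,\bullet),\lambda_i)$. Thus
\[
\phi=u+b,\qquad \rho:=\sum_ie_i\nu_i,\qquad u:=G_t\rho,\qquad b:=\sum_ie_ib_i,
\]
and $u\in\DD$ is bounded and locally Lipschitz.

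Fix $i$ and an integer $n\geq0$. The points $x_j$ with $B_j\cap B_i\neq\emptyset$ and $2^nr_i\leq r_j<2^{n+1}r_i$ are $\delta2^nr_i$-separated and lie within $2^{n+2}r_i$ of $x_i$. So there are at most $C\delta^{-3}$ of them. As $\int b_ib_j\leq Cr_i$, summation over $n$ yields
\begin{align}
\sum_{j:\,r_j\geq r_i}\int b_ib_j\leq C_\delta\, r_i\log\frac1{r_i}\leq C_\delta,\qquad
\sum_{\substack{j\neq i:\ r_j\geq r_i\\ B_j\cap B_i\neq\emptyset}}\frac1{\Id(x_i,x_j)}\leq\frac{C_\delta}{d_i}.\label{overlap}
\end{align}

A {\it weight} is either $\chi=1$, or a positive function $\chi=Gk$ where $k$ is bounded with compact support and $|k|\leq(1+c_0^{-1})\chi$. By Harnack's inequality and (\ref{grad}), a weight has comparable values at points of bounded distance, and $|\nabla\chi|\leq C\chi$. The first step is a weighted form of the stability of matter.

\begin{Lemma}\label{elec}
For every weight $\chi$ and every $\eta\in(0,1)$, in the sense of quadratic forms,
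\[
U_\chi+\eta T_\chi-\eta^{-1}N_\chi\geq\frac12\int\chi|\nabla u|^2+\frac12\int(L\chi)\phi^2+cJ_\chi-C_\eta\int_{\Lambda^3}\chi .
\]
\end{Lemma}

{\it Proof.} Let $k=L\chi$. By definition of $u$,
\[
U_\chi=\sum_ie_i(\chi u)(x_i)-\sum_ie_i^2\lambda_i\chi(x_i)+\sum_{i\neq j}e_ie_j(\chi b_i)(x_j).
\]
Away from $\Sigma$ we have $L(\chi u)=\chi\rho+ku-2\nabla\chi\cdot\nabla u$. Hence $Lb_i=\delta_{x_i}-\nu_i$ gives
\[
\sum_ie_i(\chi u)(x_i)=\rho(\chi u)+\rho(\chi b)+\int b\,(ku-2\nabla\chi\cdot\nabla u).
\]
The bounded elements of $\DD$ form an algebra, so we may integrate by parts:
\[
\rho(\chi u)=\int\chi\big(|\nabla u|^2+t1_\Sigma u^2\big)+\frac12\int ku^2 .
\]
Since $u^2+2ub=\phi^2-b^2$ and $\nu_i(\chi b_i)=0$, it follows that
\begin{align}
U_\chi\geq{}&\int\chi|\nabla u|^2+\frac12\int k(\phi^2-b^2)-2\int b\,\nabla\chi\cdot\nabla u\nonumber\\
&-\sum_ie_i^2\lambda_i\chi(x_i)+\sum_{i\neq j}e_ie_j(\delta_{x_j}+\nu_j)(\chi b_i).\label{ident}
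\end{align}
By (\ref{overlap}), $\int\chi b^2\leq C_\delta N_\chi$. So the first line of the right hand side is at least $\frac12\int\chi|\nabla u|^2+\frac12\int k\phi^2-C_\delta N_\chi$.

All terms of the last sum in (\ref{ident}) are nonnegative. Call a positive particle $i$ {\it crowded} if $d_i<\delta d_i^-/4$. Then $\lambda_i=2C_0\delta/d_i$, a nearest neighbour $j$ of $i$ is positive, and $b_i(x_j)\geq(c-2C_0\delta)/d_i$. We fix $\delta$ so small that the term $(i,j)$ exceeds $e_i^2\lambda_i\chi(x_i)$ by at least $c\chi(x_i)/d_i$.

A positive particle which is not crowded has $d_i\geq\delta d_i^-/4$. If $d_i^-=1$, then $1/d_i\leq C$. Otherwise assign it to a nearest negative particle $j$, so that $d_i^-\geq d_j$. By the packing argument used for (\ref{overlap}), at most $C$ particles with $2^nd_j\leq d_i^-<2^{n+1}d_j$ are assigned to $j$. The sum of $1/d_i$ over all particles assigned to $j$ is therefore at most $C/d_j$. Let $J_\chi^-$ be the contribution of the negative particles to $J_\chi$. We have shown that the second line of (\ref{ident}) is at least $cJ_\chi-CJ_\chi^--CN_\chi$.

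Next we claim that $J_\chi^-\leq\eta T_\chi+C_\eta N_\chi$ for all $\eta\in(0,1)$. Let $I$ be a set of labels of negative particles, and freeze all other variables. Let $v(x)$ be the maximum over $j\notin I$ of $\Id(x,x_j)^{-1}1_{\K_1(x_j)}(x)$. Then $\int_{\K_2(a)}v^{5/2}$ is at most $C$ times the number of frozen particles in $\K_3(a)$. Apply the Lieb--Thirring inequality to $\theta_a\gamma\theta_a$, where $\gamma$ is the one-particle density matrix of a species in $I$, and integrate over the frozen variables. This gives
\[
\sum_{i\in I}\int(\theta_a^2v)(x_i)|\Psi|^2\leq\eta\sum_{i\in I}\|\nabla_i(\theta_a(x_i)\Psi)\|^2+C_\eta\int N(\K_3(a))|\Psi|^2 .
\]
Now choose $I$ uniformly at random. With probability at least $1/4$, a given negative particle lies in $I$ and its nearest neighbour does not. Averaging over $I$, multiplying by $\chi(a)$ and summing over $a$ proves the claim, after renaming $\eta$.

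Finally, (\ref{NJ}) gives $N_\chi\leq\eta'J_\chi+C_{\eta'}\int_{\Lambda^3}\chi$ for every $\eta'>0$. This absorbs all multiples of $N_\chi$. \qed

For $\chi=1$ the lemma gives
\begin{align}
H_t\geq c\Big(T+J+\int|\nabla u|^2\Big)+N-C\vol(\Lambda^3).\label{stab}
\end{align}
By (\ref{weyl}), $\mathrm{e}^{-\beta H_t}$ is thus of trace class, and the free energy $F_t$ of $H_t$ satisfies $-C\vol(\Lambda^3)\leq F_t\leq0$. We write $\av{\bullet}$ for expectations in the Gibbs state of $H_t$. All moments of $H_t$ and $N$ are finite in this state, and consequently so are the expectations below.

Let $q$ be the form of $H_t$. Choose an orthonormal eigenbasis $\Psi_\alpha$, each vector lying in one sector, with eigenvalues $\mathcal{E}_\alpha$ and Gibbs probabilities $w_\alpha$. For an operator $B$ which maps each $\Psi_\alpha$ into the form domain, let
\[
\mathcal{Q}(B):=\sum_\alpha w_\alpha\big(q(B\Psi_\alpha)-\mathcal{E}_\alpha\|B\Psi_\alpha\|^2\big).
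\]
The energy-entropy inequality states that
\begin{align}
\beta\mathcal{Q}(B)+y\av{B^*B}+\mathrm{e}^{-y}\av{BB^*}\geq0\qquad(y\geq0).\label{eeb}
\end{align}
To prove it, put $x=\beta(\mathcal{E}_{\alpha'}-\mathcal{E}_\alpha)$ in the inequality $x+y+\mathrm{e}^{-x-y}\geq0$, multiply by $w_\alpha|(\Psi_{\alpha'},B\Psi_\alpha)|^2$, and sum over $\alpha,\alpha'$. We apply it first to the removal of a particle.

\begin{Lemma}\label{rem}
For every weight, $\av{U_\chi}+c\av{T_\chi}\leq C\av{N_\chi}+C\int_{\Lambda^3}\chi$.
\end{Lemma}

{\it Proof.} Fix a species $s$, a point $a\in\NN\cap\Lambda^2$, and a Lipschitz function $0\leq\theta\leq1$ which vanishes outside $\K_2(a)$ and has $|\nabla\theta|\leq C$. Let $(\omega_n)$ be a Dirichlet eigenbasis of $\nabla_s^\dagger\nabla_s$ on $\Lambda\cap\K_3(a)$, with eigenvalues $\tau_n$. Let $B_n$ be the annihilation operator of $\theta\omega_n$. Writing $i\in s$ for the particles of species $s$, we have
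\[
\sum_n\tau_n\av{B_n^*B_n}=\sum_\alpha w_\alpha\sum_{i\in s}\|\nabla_i(\theta(x_i)\Psi_\alpha)\|^2=:\mathcal{T}.
\]
By Parseval's identity, $\sum_nq(B_n\Psi_\alpha)$ is the sum over $i\in s$ of the energy of all particles other than $i$, weighted with $\theta(x_i)^2$. We subtract the eigenvalue equation, tested with $\sum_{i\in s}\theta(x_i)^2\Psi_\alpha$. Only the terms involving particle $i$ remain. Using $\mathrm{Re}(\nabla(\theta^2\Psi),\nabla\Psi)=|\nabla(\theta\Psi)|^2-|\nabla\theta|^2|\Psi|^2$, we obtain
\[
\sum_n\mathcal{Q}(B_n)\leq-\frac{\mathcal{T}}{2m_s}-\av{U^s_{\theta^2}}+C\av{N(\K_2(a))},
\]
where $U^s_{\theta^2}$ is the part of $U_{\theta^2}$ with $i\in s$. Now sum (\ref{eeb}) with $y_n=\beta\tau_n/(4m_s)$. Since $\av{B_nB_n^*}\leq1+\av{B_n^*B_n}$ for either statistics, (\ref{weyl}) yields
\[
\frac{\mathcal{T}}{4m_s}+\av{U^s_{\theta^2}}\leq C+C\av{N(\K_2(a))}.
\]
Take $\theta=\theta_a(\chi/\chi_a)^{1/2}$ with $\chi_a=\sup_{\K_2(a)}\chi$. Multiply by $\chi_a$, sum over $s$ and $a$, and use $|\nabla(\theta\Psi)|^2\geq\frac12\theta^2|\nabla\Psi|^2-|\nabla\theta|^2|\Psi|^2$. \qed

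Next we insert a particle. Let $\bar N:=\sup_x\av{N(\K_1(x))}\leq\av{N}<\infty$.

\begin{Lemma}\label{ins}
If $\K_5(z)\subset\Lambda$, then
\[
\av{\int_{\K_1(z)}\phi^2}\leq C\av{J(\K_2(z))+\int_{\K_1(z)}|\nabla u|^2}+C(1+\bar N).
\]
\end{Lemma}

{\it Proof.} The mean of $\phi$ over $\K_1(z)$ is
\[
\bar\phi=\sum_ie_ih(x_i),\qquad h:=G_t1_{\K_1(z)}/\vol(\K_1(z)).
\]
Here $0\leq h\leq C$ and $\int|\nabla h|^2\leq C$. Let $a\in\NN\cap\Lambda^1$. By (\ref{grad}), $|\nabla h|\leq C$ on $\K_1(a)$. If $\Id(a,z)\geq4$, then $h$ is harmonic on $\K_3(a)$, and the mean value and Poincar\'e inequalities improve this to $|\nabla h|^2\leq C\int_{\K_3(a)}|\nabla h|^2$. Summing over $a$,
\begin{align}
\av{\sum\nolimits_i|\nabla_i\bar\phi|^2}\leq C\bar N.\label{meas}
\end{align}

The new particle will be put into an empty ball, whose size is adapted to the local particle number. Let $0\leq\kappa\leq1$ be $1$-Lipschitz, equal to $1$ on $\K_1(z)$ and zero outside $\K_2(z)$. Put $n(X)=1+\sum_i\kappa(x_i)^2$, so that $\sum_i|\nabla_in|^2\leq4n$. For integers $j\geq0$ let
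\[
\xi_j(X):=\cos\Big(\frac\pi2(\log_8n(X)-j)\Big)\ \text{ if }|\log_8n(X)-j|\leq1,
\]
and $\xi_j(X):=0$ otherwise. Then $\sum_j\xi_j^2=1$ and $\sum_{i,j}|\nabla_i\xi_j|^2\leq C$.

Let $M_j=2\cdot8^{j+1}$ and $\ell_j=c2^{-j}$, with $c$ so small that $\K_1(z)$ contains $M_j$ disjoint balls $\K_{3\ell_j}(z_{jl})$, $1\leq l\leq M_j$. If $\xi_j(X)\neq0$, at least half of these balls contain no particle. Hence
\[
\pi_{jl}(X):=\min\big(1,(\Id(z_{jl},X)/\ell_j-2)_+\big)
\quad\text{satisfies}\quad \frac12\leq\sum_{j,l}\frac{\xi_j^2\pi_{jl}^2}{M_j}\leq1,
\]
and $\sum_i|\nabla_i\pi_{jl}|^2\leq\ell_j^{-2}$.

Fix a species $s$, and let $\omega_{jl}$ be a normalized Dirichlet ground state of $\nabla_s^\dagger\nabla_s$ on $\K_{\ell_j}(z_{jl})$. By (S), its one-particle energy $\epsilon_{jl}$ in $H_t$ is at most $C\ell_j^{-2}$. The heat kernel bound at time $\ell_j^2$ gives $|\omega_{jl}|^2\leq C\ell_j^{-3}$. With $\mathsf{a}^*$ the creation operator, define
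\[
\gamma:=\big(1+(-e_s\bar\phi)_+\big)^{1/2},\qquad g_{jl}:=M_j^{-1/2}\xi_j\pi_{jl}\gamma,\qquad B_{jl}:=\mathsf{a}^*(\omega_{jl})\,g_{jl}.
\]
The function $g_{jl}$ vanishes if some particle lies within $2\ell_j$ of $z_{jl}$. So the terms in the (anti)symmetrization of $\omega_{jl}\otimes g_{jl}\Psi_\alpha$ have disjoint supports, and there are no exchange terms. Testing the eigenvalue equation with $g_{jl}^2\Psi_\alpha$, we find
\[
\mathcal{Q}(B_{jl})=\av{\sum_i\frac{|\nabla_ig_{jl}|^2}{2m_i}+g_{jl}^2\Big(\epsilon_{jl}+e_s\int|\omega_{jl}|^2\phi\Big)}.
\]
On the support of $\xi_j$ we have $\ell_j^{-2}\leq Cn^{2/3}$. Furthermore,
\[
\sum_{j,l}g_{jl}^2|\omega_{jl}|^2\leq C\gamma^21_{\K_1(z)},\qquad \gamma^2e_s\bar\phi=e_s\bar\phi-(-e_s\bar\phi)_+^2 .
\]
Write $\phi=\bar\phi+(\phi-\bar\phi)$ and set $O:=\|\phi-\bar\phi\|_{\mathrm{L}^2(\K_1(z))}$. With (\ref{meas}) we get
\begin{align}
\sum_{j,l}\mathcal{Q}(B_{jl})\leq-\frac12\av{(-e_s\bar\phi)_+^2}+C\av{(1+|\bar\phi|)(n^{2/3}+O)}+C\bar N.\label{gain}
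\end{align}

On the other hand, the Cauchy--Schwarz inequality shows that
\[
\av{B_{jl}B_{jl}^*}\leq\av{\sum_{i\in s}1_{\K_{\ell_j}(z_{jl})}(x_i)\,g_{jl}(X\setminus x_i)^2}.
\]
For fixed $j$, each $l$ receives a contribution from at most one $i$, and each $i$ contributes to at most one $l$. Removing a particle changes $\bar\phi$ by at most $C$. Therefore
\[
\sum_{j,l}\av{B_{jl}B_{jl}^*}\leq C\av{(1+|\bar\phi|)\sum_j\min(1,n/M_j)}\leq C\av{(1+|\bar\phi|)n^{2/3}}.
\]
Insert this and (\ref{gain}) into (\ref{eeb}) with $y=0$, and add the results for one positive and one negative species. By Cauchy--Schwarz,
\[
\av{\bar\phi^2}\leq C\av{n^{4/3}+O^2}+C\bar N .
\]
The Poincar\'e inequality and (\ref{overlap}) give $O^2\leq C\int_{\K_1(z)}|\nabla u|^2+CN(\K_2(z))$. The lemma now follows from (\ref{NJ}). \qed

We call $\Lambda$ {\it round} if it is a bounded union of open balls of radius $5$. The three lemmas combine to give observation (i).

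\begin{Proposition}\label{loc}
If $\Lambda$ is round, then for all $x\in M$
\[
\av{T(\K_1(x))+J(\K_1(x))+\int_{\K_1(x)}\big(|\nabla u|^2+u^2+\phi^2\big)}\leq C .
\]
\end{Proposition}

{\it Proof.} Let $Z$ be a maximal $1$-separated subset of $\{z:\K_5(z)\subset\Lambda\}$, so that $\Lambda\subset Z^6$. Let $W=1_{Z^1}$, and for $0<\varepsilon\leq1$ put
\[
\chi:=(L+\varepsilon W)^{-1}1_{\K_1(x)}=G\big(1_{\K_1(x)}-\varepsilon W\chi\big).
\]
We have $\chi\geq c_0$ on $\K_1(x)$, so $\chi$ is a weight. Since $(L+\varepsilon W)^{-1}(\varepsilon W)\leq1$, we also have $\varepsilon\int W\chi\leq\vol(\K_1(x))$. By Harnack's inequality,
\begin{align}
\int_{\Lambda^3}\chi\leq C\sum_{z\in Z}\chi(z)\leq C\int W\chi\leq C/\varepsilon.\label{mass}
\end{align}
Lemma \ref{elec}, with a small fixed $\eta$, and lemma \ref{rem} give
\[
c\av{T_\chi+J_\chi+\int\chi|\nabla u|^2}+\frac12\av{\int_{\K_1(x)}\phi^2}\leq\frac C\varepsilon+\frac\varepsilon2\av{\int W\chi\phi^2},
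\]
with constants independent of $\varepsilon$. By lemma \ref{ins} and (\ref{mass}), the last term is at most
\[
C\varepsilon\av{J_\chi+\int\chi|\nabla u|^2}+C(1+\bar N).
\]
We fix $\varepsilon$ so small that the first part is absorbed on the left. Then
\[
\av{T(\K_1(x))+J(\K_1(x))+\int_{\K_1(x)}\big(|\nabla u|^2+\phi^2\big)}\leq C(1+\bar N).
\]
Taking the supremum over $x$ and using (\ref{NJ}) and Jensen's inequality, we get $\bar N^{4/3}\leq C(1+\bar N)$. Thus $\bar N\leq C$. The bound for $u=\phi-b$ follows from (\ref{overlap}). \qed

We turn to observation (ii). As $t\to\infty$, the kernels $R_t$ increase, pointwise and as quadratic forms, to a kernel $R_\Sigma$ which is harmonic in each variable off $\Sigma$. Let $H_\Sigma(\Lambda)$ be defined like $H_t$, with $R_\Sigma$ in place of $R_t$, and let $F_\Sigma(\Lambda)$ be its free energy. On each sector the eigenvalues of $H_t$ converge to those of $H_\Sigma(\Lambda)$. By (\ref{stab}) and dominated convergence, $F_t\to F_\Sigma(\Lambda)$. By the min-max principle, $F$ and $F_\Sigma$ decrease when the container is enlarged.

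Let $G_\Sigma=G-R_\Sigma$ and $\DD_\Sigma=\{v\in\DD:v=0\text{ a.e.\ on }\Sigma\}$. For signed measures $\sigma$ of finite energy in $\Lambda^1$, monotone convergence of the forms $\|\nabla v\|_2^2+t\int_\Sigma v^2$ gives
\begin{align}
G_\Sigma(\sigma,\sigma)=\sup_{v\in\DD_\Sigma}\Big(2\sigma(v)-\int|\nabla v|^2\Big).\label{dir}
\end{align}

\begin{Proposition}\label{ground}
If $\Lambda$ is round and $\Sigma$ is a conductor for $\Lambda$, then
\[
0\leq F(\Lambda)-F_\Sigma(\Lambda)\leq C\,\vol(\Sigma^1).
\]
\end{Proposition}

{\it Proof.} By the resolvent identity, $\partial_tH_t=-\frac12\int_\Sigma\phi^2$. This is bounded by a multiple of $N^2$, so (\ref{stab}) allows us to differentiate the partition function sector by sector:
\[
-\partial_tF_t=\frac12\int_\Sigma\av{\phi^2}.
\]
Outside $\overline\Lambda$ we have $(L+t1_\Sigma)\phi=0$, so $\phi^2$ is subharmonic there. Proposition \ref{loc} and the mean value inequality give $\av{\phi(x)^2}\leq C$ for all $x\in\Sigma^2$.

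We need an improvement which is integrable in $t$. Let $h_t$ be the minimizer in
\[
\mathcal{C}(t):=\min\Big\{\int|\nabla h|^2+t\int_\Sigma h^2:\ 1-h\in\mathrm{H}_0^{1,2}(\Sigma^1)\Big\}.
\]
If $\xi$ is a real function of the configuration with $\av{\xi^2}\leq1$, then $v(x)=\av{\xi\phi(x)}$ solves $(L+t1_\Sigma)v=0$ on $\Sigma^2$, and $|v|\leq C$ there. The maximum principle gives $|v|\leq Ch_t$ on $\Sigma^1$. Taking the supremum over $\xi$, we get $\av{\phi(x)^2}\leq Ch_t(x)^2$ on $\Sigma$.

The function $\mathcal{C}$ is concave and nonnegative, with $\mathcal{C}'(t)=\int_\Sigma h_t^2$ for almost all $t$. The test function $\min(1,\Id(\bullet,\Sigma))$ shows $\mathcal{C}(t)\leq\vol(\Sigma^1)$. Hence $0\leq-\partial_tF_t\leq C\mathcal{C}'(t)$, and we integrate over $t>0$. \qed

For observation (iii), let $\Lambda$ be round and let $\Gamma$ be the Gibbs state of $H(\Lambda)$. From now on $\av{\bullet}$, $u$, $\nu_i$ and $U_\chi$ refer to $t=0$. For $A\subset\NN$ put $\theta_A=(\sum_{a\in A}\theta_a^2)^{1/2}$.

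We use localization in Fock space, as presented in the appendix of part II of \cite{HLS}. It provides a state $\Gamma_A$, commuting with the particle numbers, whose reduced density matrices are those of $\Gamma$ multiplied on both sides by $\theta_A$ in each variable. The entropies $S(A)=-\tr\,\Gamma_A\log\Gamma_A$ satisfy $S(\emptyset)=0$ and
\begin{align}
S(A\cup A')+S(A\cap A')\leq S(A)+S(A').\label{ssa}
\end{align}
This is the strong subadditivity of \cite{LR}, applied after the isometry $\omega\mapsto(\theta_a\omega)_a$ has been lifted to Fock space. The entropies are finite by (\ref{weyl}), since $\Gamma_A$ has finite kinetic energy and particle number.

Enumerate $\NN$, and define the free energy of the cell $a$ by
\begin{align*}
f_a:={}&\sum_\alpha w_\alpha\sum_i\int\theta_a(x_i)^2\Big(\frac{|\nabla_i\Psi_\alpha|^2}{2m_i}+(\Psi_\alpha,V_i\Psi_\alpha)\Big)+\frac12\av{U_{\theta_a^2}}-\frac{S_a}\beta,\\
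S_a:={}&S(\{a':a'\leq a\})-S(\{a':a'<a\}).
\end{align*}
Only finitely many $f_a$ and $S_a$ are nonzero. By telescoping and (\ref{ssa}),
\begin{align}
\sum_{a\in\NN}f_a=F(\Lambda),\qquad S(A)\geq\sum_{a\in A}S_a.\label{tele}
\end{align}

\begin{Proposition}\label{restr}
Let $A\subset\NN$ be finite or cofinite, and let $D:=\{0<\theta_A<1\}$. Let $\Sigma$ be compact with $\Id(\Sigma,A)\geq15$, and suppose that
\begin{align}
\int_{D^5}v^2\leq P\int|\nabla v|^2\quad\text{for all }v\in\DD_\Sigma.\label{fried}
\end{align}
Then $F_\Sigma(\Lambda\cap A^5)\leq\sum_{a\in A}f_a+C_P\vol(D^5)$.
\end{Proposition}

{\it Proof.} We use $\Gamma_A$ as a trial state in the Gibbs variational principle for $H_\Sigma(\Lambda\cap A^5)$. Its entropy is bounded below by (\ref{tele}). Its one-particle energy, without the terms containing $R_\Sigma$, differs from the corresponding part of $\sum_{a\in A}f_a$ by at most $C\av{T(D)+N(D)}$. This is at most $C\vol(D^5)$ by proposition \ref{loc}.

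It remains to compare the Coulomb energies. Write $\zeta=\theta_A^2$ and $\zeta_i=\zeta(x_i)$. Since $\zeta_i\geq\zeta_i^2$ and $R_\Sigma\geq0$, the remaining energy of $\Gamma_A$ is at most $\frac12\av{\mathcal{I}}$, where
\[
\mathcal{I}:=\sum_{i\neq j}\zeta_i\zeta_je_ie_jG(x_i,x_j)-\sum_{i,j}\zeta_i\zeta_je_ie_jR_\Sigma(x_i,x_j).
\]
Let $\|\bullet\|_*$ be the norm of $\mathrm{H}^{1,2}(D^5)$, and put $\Theta^2:=\|u\|_*^2+J(D^5)$. Proposition \ref{loc} gives $\av{\Theta^2}\leq C\vol(D^5)$. So it suffices to prove, for every configuration,
\begin{align}
\mathcal{I}-U_\zeta\leq C_P\Theta^2.\label{goal}
\end{align}

Put $\sigma=\sum_i\zeta_ie_i\nu_i$, $Y_{ii}=-\lambda_i$, and $Y_{ij}=G(x_i,x_j)-G(\nu_i,\nu_j)$ for $i\neq j$. By harmonicity, $R_\Sigma(\nu_i,\nu_j)=R_\Sigma(x_i,x_j)$. Therefore
\begin{align}
\mathcal{I}-U_\zeta=G_\Sigma(\sigma,\sigma)-\sigma(u)-\sum_{i,j}\zeta_i(1-\zeta_j)e_ie_jY_{ij}.\label{split}
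\end{align}
For $i\neq j$ we have $0\leq Y_{ij}\leq G(x_i,x_j)$, and $Y_{ij}=0$ unless $B_i$ meets $B_j$. If a term of the last sum is nonzero, a minimizing geodesic from $x_i$ to $x_j$ meets $D$, so both points lie in $D^1$. By (\ref{overlap}), the sum is at most $CJ(D^1)$ in absolute value.

Next, since $\rho(\zeta v)=\int\nabla u\cdot\nabla(\zeta v)$, we have for $v\in\DD$
\[
\tau(v):=\sigma(v)-\int\zeta\,\nabla u\cdot\nabla v=\int v\,\nabla\zeta\cdot\nabla u+\sum_ie_i\,\nu_i\big((\zeta_i-\zeta)v\big).
\]
We claim that
\begin{align}
|\tau(v)|\leq C\Theta\|v\|_*.\label{tau}
\end{align}
This is clear for the integral. In the sum only particles in $D^1$ contribute, so the sum is bounded by
\[
C\sum_{a\in\NN\cap D^2}\mu_a(|v|),\qquad\mu_a:=\sum_{x_i\in\K_1(a)}r_i\nu_i .
\]
Compare $\mu_a$ with the function $k_a=\sum_{x_i\in\K_1(a)}d_i^{-2}1_{\K_{d_i/2}(x_i)}$. Since $G$ is locally comparable to $1/\Id$, a term by term comparison gives $G(\mu_a,\mu_a)\leq CG(k_a,k_a)$. By the dual Sobolev inequality, H\"older's inequality and (\ref{NJ}),
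\[
G(k_a,k_a)\leq C\|k_a\|_{6/5}^2\leq C\Big(\sum_{x_i\in\K_1(a)}d_i^{3/5}\Big)^{5/3}\leq CN(\K_1(a))^{4/3}\leq CJ(\K_1(a)).
\]
Multiplying $|v|$ by a cutoff function, we deduce
\[
\mu_a(|v|)\leq CJ(\K_1(a))^{1/2}\|v\|_{\mathrm{H}^{1,2}(\K_3(a))}.
\]
Summation over $a$ proves (\ref{tau}).

Now let $v\in\DD_\Sigma$ and $y=\|\nabla v-\zeta\nabla u\|_2$. Completing the square,
\[
2\sigma(v)-\int|\nabla v|^2-\sigma(u)=\int(\zeta^2-\zeta)|\nabla u|^2-y^2+2\tau(v)-\tau(u).
\]
The function $v-\zeta u$ lies in $\DD_\Sigma$, and its gradient has norm at most $y+C\Theta$. So (\ref{fried}) gives $\|v\|_*\leq C_P(y+\Theta)$. By (\ref{tau}), the right hand side above is at most $-y^2+C_P\Theta(y+\Theta)$, which is bounded by a constant times $\Theta^2$. In view of (\ref{dir}) and (\ref{split}), this proves (\ref{goal}). \qed

{\it Proof of theorem \ref{main}.} We first show that $|f_a|\leq C$. Apply proposition \ref{restr} with $\Sigma=\emptyset$, and with $A=\{a\}$ or $A=\NN\setminus\{a\}$. In both cases $D\subset\K_2(a)$, so (\ref{fried}) follows from the Sobolev inequality. The two choices give
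\[
-C\leq F(\Lambda\cap\K_5(a))\leq f_a+C,\qquad F(\Lambda)\leq F(\Lambda)-f_a+C .
\]

Let $\Omega$ be nonempty, bounded and open, and let $\Lambda\supset\Omega^{100}$ be round. We will show that
\begin{align}
\Big|F(\Omega)-\sum_{a\in\NN\cap\Omega}f_a\Big|\leq C\area(\Omega).\label{disc}
\end{align}
In both halves of the argument, $\Sigma^1$ and $D^5$ lie in $(\partial\Omega)^{70}$, so their volumes are at most $C\area(\Omega)$. Also, each point of $D^5$ lies within distance $40$ of the centre of a unit ball contained in $\Sigma$. Summing the Poincar\'e inequality over balls of radius $41$, around a maximal $1$-separated set of such centres, gives (\ref{fried}) with $P\leq C$.

For the upper bound, take
\[
A=\{a\in\NN\cap\Omega:\Id(a,\partial\Omega)\geq20\},\qquad\Sigma=\{x:\Id(x,\partial\Omega)\leq1\}.
\]
The set $A^5$ is round and contained in $\Omega$. Propositions \ref{ground} and \ref{restr} give
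\[
F(\Omega)\leq F(A^5)\leq F_\Sigma(A^5)+C\area(\Omega)\leq\sum_{a\in A}f_a+C\area(\Omega).
\]

For the lower bound, take
\[
A=\{a\in\NN:\Id(a,\Omega)\geq60\},\qquad\Sigma=\{x:29\leq\Id(x,\Omega)\leq31\}.
\]
Let $\Lambda_1=\Omega^5$, and let $\Lambda_2$ be the union of all balls of radius $5$ in $\Lambda$ which meet $A^5$. Then $\Lambda_2\supset\Lambda\cap A^5$, the set $\Lambda_1\cup\Lambda_2\subset\Lambda$ is round, and $\Sigma$ is a conductor for it. The space $\DD_\Sigma$ is the orthogonal sum of the functions living on the two sides of $\Sigma$. By (\ref{dir}), $G_\Sigma$ therefore vanishes on $\Lambda_1\times\Lambda_2$, and so
\[
F_\Sigma(\Lambda_1\cup\Lambda_2)=F_\Sigma(\Lambda_1)+F_\Sigma(\Lambda_2).
\]
Moreover, $F_\Sigma(\Lambda_1)\leq F(\Lambda_1)\leq F(\Omega)$. Propositions \ref{ground} and \ref{restr} now give
\begin{align*}
F(\Lambda)\leq F(\Lambda_1\cup\Lambda_2)&\leq F(\Omega)+F_\Sigma(\Lambda\cap A^5)+C\area(\Omega)\\
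&\leq F(\Omega)+\sum_{a\in A}f_a+C\area(\Omega).
\end{align*}
By (\ref{tele}), this means $F(\Omega)\geq\sum_{a\notin A}f_a-C\area(\Omega)$. In both bounds the index set differs from $\NN\cap\Omega$ by at most $C\area(\Omega)$ points. This proves (\ref{disc}).

The numbers $f_a$ depend on $\Lambda$ and $\beta$, but not on $\Omega$. Let $\Lambda$ run through concentric balls which exhaust $M$, and pass to a subsequence along which every $f_a$ converges. The limits satisfy (\ref{disc}) for all $\Omega$. The constants are uniform in $\beta\geq\beta_0$, so a second subsequential limit $\beta\to\infty$ gives the same statement at zero temperature. Finally, $f:=\sum_af_a\theta_a^2/\int\theta_a^2$ is bounded and satisfies (\ref{haupt}). \qed

\section{Proof of theorem \ref{flat}}\label{bew2}

Let $v_r=4\pi r^3/3$. We use the following facts about pointed Gromov--Hausdorff limits of complete $3$-manifolds with uniform lower bounds on the Ricci curvature and on the volumes of unit balls.
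\begin{itemize}
\item The volume measures converge to the Hausdorff measure $\mathcal{H}^3$ of the limit, and $\mathcal{H}^3(\K_r(p))/v_r\to1$ as $r\to0$ for almost every point $p$ of the limit \cite{Co,CC}. If $\mathrm{Ric}\geq0$, a ball of almost Euclidean volume is close to a Euclidean ball \cite{Co}.
\item The heat kernels converge along convergent sequences of points \cite{AHT}.
\item Suppose that the limit ball satisfies $\mathrm{H}_0^{1,2}(\K_r)=\bigcap_{\varepsilon>0}\mathrm{H}_0^{1,2}(\K_{r+\varepsilon})$, as Euclidean balls do. Then the Dirichlet eigenvalues of the $r$-balls converge. Along a subsequence, the elements of orthonormal eigenbases converge strongly in $\mathrm{L}^2$ to those of an eigenbasis of the limit \cite{AH}.
\end{itemize}

\begin{Lemma}\label{cont}
If $(M,y_n)$ converges to $(\IR^3,0)$, then for every $r>0$ the free energy $F(\K_r(y_n))$ converges to that of the Euclidean $r$-ball.
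\end{Lemma}

{\it Proof.} It suffices to prove this along a subsequence. By (G) and dominated convergence, the Green's functions converge locally uniformly off the diagonal. Use convergent Dirichlet eigenbases to identify all one-particle spaces with $\ell^2$.

On a fixed sector the Hamiltonian is then $\mathsf{T}_n+\mathsf{U}_n$ plus a constant, where the kinetic energy $\mathsf{T}_n$ is diagonal. Its entries converge, and by (\ref{weyl}) the $j$-th one-particle eigenvalue is at least $c_rj^{2/3}$. So $(\mathsf{T}_n+1)^{-1/2}$ converges in norm.

For each $j$, the $j$-th eigenfunctions are bounded uniformly in $n$ by the heat kernel bound. Also $G\leq C_0/\Id$ is uniformly integrable near the diagonal. Hence every matrix element of the interaction $\mathsf{U}_n$ converges. Moreover, $|\mathsf{U}_n|\leq\eta\mathsf{T}_n+C_\eta$ for every $\eta>0$, uniformly in $n$. It follows that $|\mathsf{U}_n|^{1/2}(\mathsf{T}_n+1)^{-1/2}$ has uniformly small norm on the orthogonal complement of a large finite set of basis vectors. So $(\mathsf{T}_n+1)^{-1/2}\mathsf{U}_n(\mathsf{T}_n+1)^{-1/2}$ converges in norm as well.

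This gives norm resolvent convergence, and hence convergence of the eigenvalues, on each sector. By (\ref{stab}) and the above eigenvalue bound, dominated convergence applies to the partition functions. For $\beta=\infty$, (\ref{stab}) shows that only finitely many sectors matter. \qed

{\it Proof of theorem \ref{flat}.} a) Let $f$ be as in theorem \ref{main}, and fix $r\geq2$. Call $x\in M$ {\it good} if
\[
|\vol(\K_r(x))-v_r|\leq r^2,\qquad\Big|\int_{\K_r(x)}f-f_{\IR^3}v_r\Big|\leq C'r^2,
\]
where $C'$ is a large constant independent of $r$. If $(M,y_n)\to(\IR^3,0)$, then $\limsup_n\area(\K_r(y_n))\leq Cr^2$ by volume convergence. So (\ref{haupt}), lemma \ref{cont} and the Euclidean case of (\ref{perest}) show that $y_n$ is eventually good. Consequently, every point with a sufficiently large and sufficiently Euclidean neighbourhood is good, and the volume fraction of good points in $\Omega_n$ tends to $1$. By Fubini's theorem,
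\[
\frac1{v_r}\int_{\Omega_n}\Big(\int_{\K_r(x)}f\Big)\vol(\Id x)=\int_M f(y)\,\frac{\vol(\K_r(y)\cap\Omega_n)}{v_r}\,\vol(\Id y).
\]
Divide by $\vol(\Omega_n)$ and let $n\to\infty$. The bad points and the set $(\partial\Omega_n)^r$ contribute $o(1)$. The left hand side becomes $f_{\IR^3}+O(1/r)+o(1)$. By (\ref{haupt}), the right hand side becomes $F(\Omega_n)/\vol(\Omega_n)+O(1/r)+o(1)$. Now let $r\to\infty$.\vspace{1.2mm}

b) Since $\area(\Omega_n)\geq c$, we have $\vol(\Omega_n)\to\infty$. Thus every compact set has vanishing volume fraction in $\Omega_n$, which settles the asymptotically Euclidean case.

Let $\mathrm{Ric}\geq0$. By \cite{Co}, it suffices to show for all $r,\varepsilon>0$ that
\[
Z:=\{x:\vol(\K_r(x))<(1-\varepsilon)v_r\}
\]
has vanishing volume fraction in $\Omega_n$. We claim that
\[
\vartheta(l):=\sup_{y\in M}\,l^{-3}\vol(Z\cap\K_l(y))\to0\quad\text{as }l\to\infty .
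\]
Given $l_n\to\infty$ and points $y_n$, pass to a limit of $(M,l_n^{-1}\Id,y_n)$. It is noncollapsed by (\ref{basic}). By the Bishop--Gromov inequality, every $x\in Z$ satisfies $\vol(\K_{r'}(x))<(1-\varepsilon)v_{r'}$ for all $r'\geq r$. So every limit point $p$ of the sets $Z\cap\K_{l_n}(y_n)$ satisfies $\mathcal{H}^3(\K_{r'}(p))\leq(1-\varepsilon)v_{r'}$ for all $r'>0$. The limit points therefore form a compact null set, and volume convergence proves the claim.

Finally, Fubini's theorem and (\ref{basic}) give
\[
cl^3\,\vol(Z\cap\Omega_n)\leq\int_{\Omega_n^l}\vol(Z\cap\K_l(y))\,\vol(\Id y)\leq\vartheta(l)\,l^3\,\vol(\Omega_n^l).
\]
For fixed $l$ we have $\vol(\Omega_n^l)/\vol(\Omega_n)\to1$. Letting first $n\to\infty$ and then $l\to\infty$ completes the proof. \qed

\end{document}
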